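# The Yau–Tian–Donaldson conjecture for surfaces with a $\mathbb C^*$-action

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth polarized surface $(X,L)$ with a nontrivial $\mathbb C^*$-action, we show that K-polystability in its original sense is equivalent to the existence of a constant scalar curvature Kähler metric, provided $X$ is not rational or $K_X\cdot L\ge0$. We also show that the equivalence fails in the remaining case: there is a blow-up of a toric surface at two points, with effective anticanonical divisor, that is K-polystable and carries no extremal metric in the polarization class.

## Introduction

The Yau–Tian–Donaldson conjecture, as formulated in [Don02], asserts that a polarized complex manifold $(X,L)$ has a constant scalar curvature Kähler (cscK) metric in $c_1(L)$ iff it is K-polystable. The condition is necessary [BDL20]. A *uniform* version of it is necessary and sufficient, by Trusiani's theorem [Tru26], which follows work of Chen–Cheng [CC21] and C. Li [Li22] (see also [BJ25, DZ25]). On the other hand, J. Liu [Liu26] found a K-polystable fivefold with no cscK metric.

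This raises the question of where the original statement holds. It does for anticanonically polarized Fano manifolds [CDS15], for manifolds of cohomogeneity one [Del20], and for toric surfaces [Don09]. Zhang and Zhou [ZZ26] recently proved it for surfaces in the *controlled cone*, defined by $K_X\cdot L<0$ and $3K_X^2L^2>2(K_X\cdot L)^2$, and asked whether this hypothesis can be weakened.

In this paper we treat surfaces with an action of the one-dimensional torus $T=\mathbb C^*$.

### Where the conjecture holds

**Theorem A.** *Let $(X,L)$ be a smooth polarized surface with a nontrivial $\mathbb C^*$-action. Assume that $X$ is not rational, or that $K_X\cdot L\ge0$. Then $c_1(L)$ contains a cscK metric iff $(X,L)$ is K-polystable.*

This applies, for instance, to every polarization of every iterated blow-up at fixed points of a decomposable ruled surface over a curve of positive genus.

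### Where it fails

The remaining surfaces are rational, with positive mean scalar curvature. They include all toric surfaces. However, Donaldson's theorem does not survive two blow-ups.

**Theorem B.** *There is a surface $X$, obtained by blowing up two points on the boundary of a smooth projective toric surface, and an ample line bundle $L$ on $X$, such that:*

1. *$-K_X$ is effective, $K_X\cdot L<0$, and $\operatorname{Aut}^0(X)=\mathbb C^*$;*
2. *$(X,L)$ is K-polystable with respect to all test configurations;*
3. *$c_1(L)$ contains no extremal metric, and in particular no cscK metric.*

Thus the controlled cone condition cannot be relaxed to positivity of the mean scalar curvature.

### Strategy and earlier work

We attach to a $T$-invariant filtration of the section ring one concave function for each point of the quotient curve, in the spirit of [BC11, WN12]. We then bound the Donaldson–Futaki invariant from below in terms of these functions. For equivariant test configurations, formulas of this kind appear in [IS17, LL24]. We need an inequality that does not assume finite generation, since we reach non-equivariant test configurations by specializing their filtrations, as in [Szé15, CS16].

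Theorem A then rests on two ideas from Donaldson's work on toric surfaces [Don02] (see also [WZ11]). The first is the reduction to functions with a single crease. The second is that a single crease which is exactly on the border of stability can be taken rational.

The rationality argument uses three moment equations at each crease. Blowing up a non-toric point turns one of these into a pair of inequalities. Two irrational creases can then compensate each other, and this yields Theorem B. The idea that irrational destabilizers can escape K-stability goes back to [ACGT08]. To identify the equality case, we use the description of asymptotically equivalent filtrations of finite type due to Boucksom and Jonsson [BJ21].

### Organization

Section 1 collects background. The lower bound for the Donaldson–Futaki invariant is proved in §2, and §3 contains the convex geometry. Theorem A is proved in §4. The polygon behind Theorem B is constructed in §5, and the theorem is proved in §6.

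### Notation and conventions

- We work over $\mathbb C$ and allow $L$ to be a $\mathbb Q$-line bundle. The integer $k$ is always sufficiently divisible.
- Test configurations are ample.
- We write $u^+=\max\{u,0\}$, and $\{u\}$ for the fractional part of $u$.
- *PL* stands for piecewise affine with finitely many pieces, and *usc* for upper semicontinuous.

## 1. Background

Throughout, $(X,L)$ is a smooth polarized surface. We set
$$R_k=H^0(X,kL),\qquad V=\tfrac12L^2,\qquad A=-K_X\cdot L/V .$$

### 1.1. Filtrations and test configurations

A *filtration* is a collection of functions $\chi\colon R_k\setminus\{0\}\to\mathbb R$, invariant under nonzero scalars, such that
$$\chi(f+f')\ge\min\{\chi(f),\chi(f')\},\qquad \chi(ff')\ge\chi(f)+\chi(f'),\qquad |\chi|\le Ck.$$
Let $\mathrm{wt}_k$ be the sum of its jumping values on $R_k$. The jumping values divided by $k$ equidistribute to a probability measure $\mathrm{DH}(\chi)$.

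Test configurations correspond to $\mathbb Z$-valued filtrations with finitely generated Rees algebra. For these, $\mathrm{wt}_k=b_0k^3+b_1k^2+O(k)$, and
$$\mathrm{DF}(\chi)=(Ab_0-2b_1)/V.$$
The pair $(X,L)$ is *K-polystable* if $\mathrm{DF}\ge0$ on normal test configurations, with equality only for products. We use the following facts, where $\mathrm M^{\rm NA}$ is the non-Archimedean Mabuchi functional. See [BHJ17] for the first two.

- **(F1)** Normalization preserves $\mathrm{DH}$ and $\mathrm M^{\rm NA}$, and does not increase $\mathrm{DF}$. A normal test configuration satisfies $\mathrm M^{\rm NA}\le\mathrm{DF}$. Equality holds iff the central fiber is reduced, iff $\chi(f^j)=j\chi(f)$ for all $f,j$. Normalized base change of order $j$ dilates $\mathrm{DH}$ and $\mathrm M^{\rm NA}$ by $j$, and makes the central fiber reduced when $j$ is sufficiently divisible.
- **(F2)** For a product test configuration, $\mathrm{DH}$ is either a Dirac mass or has no atoms.
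- **(F3)** If $\chi\le\chi'$ are filtrations of finite type whose $\mathrm{DH}$ measures have the same barycenter, then $\lim_j\chi(f^j)/j=\lim_j\chi'(f^j)/j$ for all $f$ [BJ21, Theorem A and §2].

**Lemma 1.1.** *For any test configuration, $\mathrm{DH}$ is the sum of finitely many atoms at rational points and a piecewise affine density with rational breakpoints.*

*Proof.* Present a Veronese subring of the ring of the central fiber by weight vectors of degree one, and pass to a monomial initial ideal. Up to shifts and lower order terms, the bigraded Hilbert function is a sum of Hilbert functions of polynomial rings in three of the variables. Each of these contributes the image of Lebesgue measure on a triangle under an affine function with rational values at the vertices. ∎

### 1.2. Uniform stability

Suppose $T=\mathbb C^*$ acts effectively on $X$, and linearize $L$. For a $T$-invariant filtration $\chi$ and $c\in\mathbb R$, let $\chi_c$ be obtained by adding $ci$ on the weight $i$ subspace. Let $\mathrm J(\chi)$ be the maximum of the support of $\mathrm{DH}(\chi)$ minus its barycenter, and put $\mathrm J_T(\chi)=\inf_c\mathrm J(\chi_c)$.

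The next statement is a special case of [Tru26, Theorem C].

**Theorem 1.2.** *Assume that $T$ is the identity component of its centralizer in the linear automorphism group of $X$, and that the Futaki invariant of $T$ vanishes. The following are equivalent:*

1. *$c_1(L)$ contains a cscK metric;*
2. *$c_1(L)$ contains an extremal metric;*
3. *there is $\delta>0$ such that $\mathrm M^{\rm NA}\ge\delta\,\mathrm J_T$ on $T$-equivariant test configurations.*

By (F1), one can replace $\mathrm M^{\rm NA}$ with $\mathrm{DF}$ in (3).

### 1.3. The section ring

Write $\mathbb C(X)=\mathbb C(C)(t)$, where $t$ has weight one and $C$ is a smooth projective curve of genus $g$. By [IS11], there are an interval $I=[x_-,x_+]$ and rational concave PL functions $\psi_y\colon I\to\mathbb R$, for $y\in C$, almost all zero, such that
$$R_k=\bigoplus_{i\in kI\cap\mathbb Z}t^i\,H^0\big(C,\lfloor k\Psi(i/k)\rfloor\big),\qquad \Psi(x)=\sum_y\psi_y(x)\,y .$$
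The divisor $\Psi(x)$ is semiample for rational $x$. Its degree $d(x)$ is positive in the interior of $I$.

Let $m_y(x)$ be the denominator of the slope of $\psi_y$ at $x$, and set $\kappa=2-2g-\sum_y(1-1/m_y)$. Riemann–Roch gives
$$V=\int_I d(x)\,dx,\qquad AV=d(x_-)+d(x_+)+\int_I\kappa\,dx. \tag{1.1}$$
The numbers $d(x_\pm)$ are the $L$-degrees of the source and the sink. If one of them vanishes, the corresponding fixed component is a point, and $X$ is rational. Thus $d(x_\pm)>0$ when $g\ge1$.

## 2. Invariant filtrations and concave functions

In this section we estimate the weights of a $T$-invariant filtration $\chi$, which need not be finitely generated.

### 2.1. The concave data

Set $P_y=\{(x,s):x\in I,\ s\ge-\psi_y(x)\}$. Consider the triples $(i/k,s,\lambda)$ for which there is a nonzero $t^ih\in R_k$ with $\operatorname{ord}_yh\le ks$ and $\chi(t^ih)\ge k\lambda$. This set is stable under rational convex combinations. Since the $\Psi(x)$ are semiample, its closure is the subgraph of a bounded usc concave function $G_y$ on $P_y$. On a polyhedron, such a function is continuous [GKR68].

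The function $G_y$ is nondecreasing in $s$. For $s\ge d(x)-\psi_y(x)$ it equals a concave function $\tau(x)$ that does not depend on $y$. Put
$$\beta_y(x)=G_y(x,-\psi_y(x))\le\tau(x).$$
On $\Omega=\{(x,\lambda):\lambda\le\tau(x)\}$, put
$$\psi_y^\lambda(x)=-\min\{s:G_y(x,s)\ge\lambda\},\qquad v(x,\lambda)=\sum_y\psi^\lambda_y(x).$$
These functions are concave and usc on $\Omega$. We have $\psi_y^\lambda\le\psi_y$, with equality iff $\lambda\le\beta_y$. Further, $0\le v\le d$. Indeed, $v\ge0$ at the points realized by sections, since $\sum_y\operatorname{ord}_yh=0$, and hence on all of $\Omega$ by semicontinuity.

Given a partition $C=C_-\sqcup C_+$ into nonempty sets, define a polygon $\Delta$ and a function $G$ on it by
$$\Delta=\Big\{-\sum_{C_-}\psi_y\le s\le\sum_{C_+}\psi_y\Big\},\qquad \{G\ge\lambda\}=\Big\{\tau(x)\ge\lambda,\ -\sum_{C_-}\psi^\lambda_y\le s\le\sum_{C_+}\psi^\lambda_y\Big\}.$$
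Then $G$ is bounded, usc and concave, hence continuous. Its values on the lower and upper boundary of $\Delta$ are $\inf_{C_-}\beta_y$ and $\inf_{C_+}\beta_y$. The slice of $\{G\ge\lambda\}$ over $x$ has length $v(x,\lambda)$, so
$$e(x)=\int G(x,s)\,ds$$
does not depend on the partition. We define
$$\mathcal M(\chi)=A\int_Ie-e(x_-)-e(x_+)-\int_I\kappa\tau+\sum_y\int_I\frac{\tau-\beta_y}{m_y}\ \in\mathbb R\cup\{+\infty\}. \tag{2.1}$$
By (1.1), this is unchanged when a constant is added to all the $G_y$.

### 2.2. A lower bound for the Donaldson–Futaki invariant

**Proposition 2.1.** *For any $T$-invariant filtration $\chi$:*

1. *$\mathrm{DH}(\chi)$ is the image of $V^{-1}dx\,ds$ under $G$;*
2. *$\limsup_k k^{-2}\big(\mathrm{wt}_k-k^3\int e\big)\le\frac12\big(A\int e-\mathcal M(\chi)\big)$.*

*In particular, any test configuration with the same jumping values as $\chi$ satisfies $V\cdot\mathrm{DF}\ge\mathcal M(\chi)$.*

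*Proof.* After a translation, we may assume $\chi\ge0$. For $x=i/k$, let $U_k(x,\lambda)$ be the space of $h$ such that $t^ih\in R_k$ and $\chi(t^ih)\ge k\lambda$, and let $n_k(x,\lambda)$ be its dimension. This space is zero if $\lambda>\tau(x)$. Otherwise its elements satisfy $\operatorname{ord}_yh\ge-\lfloor k\psi_y^\lambda(x)\rfloor$ for all $y$. In particular, $n_k\le kv+1$.

(1) It suffices to prove a matching lower bound for $n_k$. Let $(x,\lambda)$ be an interior point of $\Omega$, with $x$ rational and $\lambda>0$, and write $U_k=U_k(x,\lambda)$.

Taking rational convex combinations of triples, we see that $U_{k_0}\ne0$ for some $k_0$, and that $k^{-1}\min\operatorname{ord}_yU_k\to-\psi_y^\lambda(x)$ for each $y$, with respect to divisibility. As $U_k\supset U_{k_0}^{k/k_0}$, this minimum is $\le0$ outside a fixed finite set of points $y$. Given $\epsilon>0$, the moving part of $U_k$ thus has degree at least $k(v-\epsilon)$.

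Moreover, $(x,\lambda)$ lies between $(x,0)$ and another interior point of $\Omega$. Hence $U_k$ contains a multiple of a complete very ample system, and defines a birational map. The Hilbert polynomial of the image curve now gives $n_k(x,\lambda)\ge k(v-2\epsilon)$ for $k$ sufficiently divisible.

To make this uniform, take a fine rational grid $(x_j)$ in a compact interval in the interior of $\{\tau>\lambda\}$, and a level $k_1$ that works for all $x_j$. Any $(k,i)$ with $k$ large and $x_j\le i/k\le x_{j+1}$ is a nonnegative integer combination of $(k_1,k_1x_j)$ and $(k_1,k_1x_{j+1})$, plus a bounded remainder whose weight space is nonzero. Nonzero subspaces of $\mathbb C(C)$ satisfy $\dim UU'\ge\dim U+\dim U'-1$. For any fixed $\lambda'<\lambda$, we get
$$n_k(i/k,\lambda')\ge k\big(\min\{v(x_j,\lambda),v(x_{j+1},\lambda)\}-3\epsilon\big)-O(1).$$
This proves (1).

(2) We have $\mathrm{wt}_k=k\sum_i\int_0^{\tau(i/k)}n_k(i/k,\lambda)\,d\lambda$. Fix a finite set $Y\subset C$ containing all $y$ with $\psi_y\neq0$. When $kv\ge2g+|Y|$, Riemann–Roch yields
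$$n_k\le kv+1-g-\sum_{y\in Y}\{k\psi_y^\lambda\}. \tag{2.2}$$
Elsewhere, (2.2) holds up to a bounded error. By concavity, $v\ge d(x)(1-\lambda/\tau(x))$, so these errors contribute $O(k\log k)$ to $\mathrm{wt}_k$.

The function $\lambda\mapsto k\psi_y^\lambda(x)$ is constant on $[0,\beta_y]$, and is concave and strictly decreasing on $[\beta_y,\tau]$. Cut the latter interval at the points where the function is an integer. The first piece has length $o(1)$, uniformly in $x$, by continuity of $G_y$. On every other piece, the fractional part is concave, nonnegative and starts from $1$, so its mean is at least $\frac12$. Thus
$$\int_0^\tau\{k\psi^\lambda_y\}\,d\lambda\ge\beta_y\{k\psi_y\}+\tfrac12(\tau-\beta_y)-o(1). \tag{2.3}$$

On each interval where $\psi_y$ is affine, $\{k\psi_y(i/k)\}$ is periodic in $i$, with mean $\frac12(1-1/m_y)$. Finally, $e=\int_0^\tau v\,d\lambda$ is continuous, and $\sqrt e$ is concave by the Brunn–Minkowski inequality. Hence $e$ is absolutely continuous, and
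$$\sum_ie(i/k)=k\int e+\tfrac12\big(e(x_-)+e(x_+)\big)+o(1).$$
Summing over $i$, we obtain
$$\mathrm{wt}_k\le k^3\int e+\frac{k^2}2\Big(e(x_-)+e(x_+)+\int\kappa\tau-\sum_{y\in Y}\int\frac{\tau-\beta_y}{m_y}\Big)+o(k^2).$$
Since $Y$ is arbitrary, (2) follows. ∎

### 2.3. Polyhedral test configurations

Fix $y\in C$, and let $Q_y=\{-\psi_y\le s\le d-\psi_y\}$ be the polygon $\Delta$ for $C_-=\{y\}$. For a continuous function $G$ on $Q_y$, define $\mathcal M(G)$ by (2.1), where $\beta_y$ and $\tau$ are the values of $G$ on the lower and upper boundary, and $\beta_{y'}=\tau$ for $y'\ne y$. This functional is linear and continuous in the sup norm.

Call $G$ *admissible* if it is a rational concave PL function, nondecreasing in $s$, and, when $g\ge1$, independent of $s$ near the upper boundary.

**Lemma 2.2.** *If $G$ is admissible, then for some integer $j\ge1$ there is a $T$-equivariant test configuration whose concave function on $Q_y$ is $jG$, and which satisfies $V\cdot\mathrm{DF}=\mathcal M(jG)$.*

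*Proof.* Scale $G$ so that its gradients are integral, and set $\chi(t^ih)=kG(i/k,\operatorname{ord}_yh/k)$. This defines a $\mathbb Z$-valued invariant filtration. For $\lambda\le\tau(x)$, we have
$$U_k(x,\lambda)=H^0(C,\lfloor kD(x,\lambda)\rfloor),$$
where $D(x,\lambda)$ is obtained from $\Psi(x)$ by replacing the coefficient of $y$ with $-\min\{s:G(x,s)\ge\lambda\}$.

The divisor $D$ is a rational PL function of $(x,\lambda)$, and it is semiample at rational points. If $g=0$, this holds because $\deg D\ge0$. If $g\ge1$, admissibility gives $\deg D>0$. Subdivide the cone over $\Omega$ into rational simplicial cones on which $D$ is linear. The multisection ring of finitely many semiample divisors is finitely generated [Zar62], and hence so is the Rees algebra of $\chi$.

Semiampleness also shows that the $\psi^\lambda_{y'}$ are the coefficients of $D$. Thus (2.2) is an equality. Since $\psi_y^\lambda$ is PL, (2.3) is an equality up to $o(1)$. The formula for $\mathrm{DF}$ follows. ∎

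## 3. Convex functions on polygons

Let $W$ be a convex polygon, $\sigma$ a positive measure on $\partial W$, and $A>0$. Set
$$\mathcal L(f)=\int_{\partial W}f\,d\sigma-A\int_Wf.$$
We say that $(W,\sigma)$ is *stable* if $\mathcal L(f)\ge0$ for all continuous convex $f$, with equality exactly when $f$ is affine.

If $\ell$ is affine and $|\nabla\ell|=1$, the divergence theorem applied to $(\ell^+)^2\nabla\ell$ gives
$$2\int_W\ell^+\le\oint_{\partial W}(\ell^+)^2, \tag{3.1}$$
the last integral being taken with respect to arc length.

### 3.1. Reduction to one crease

Let $f$ be continuous and convex, and let $S\subset\partial W$ be a finite set containing the vertices. Let $f_S$ be the largest convex function with $f_S\le f$ on $S$. Then $f_S\ge f$, and $f_S\to f$ uniformly on $\partial W$ as $S$ becomes dense.

The domains of linearity of $f_S$ have their vertices in $S$, so they are separated by chords that do not cross. Subtracting the jump of the gradient across each chord, we find
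$$f_S=\text{affine}+\sum_jc_j\ell_j^+,\qquad c_j>0,\quad|\nabla\ell_j|=1, \tag{3.2}$$
where $\ell_j$ vanishes on the $j$th chord. The sign of each $\ell_j$ can be chosen freely.

**Lemma 3.1.** *Suppose that $\mathcal L$ vanishes on affine functions, and that $\mathcal L(\ell^+)>0$ whenever $\ell$ is affine and changes sign on $W$. Then $(W,\sigma)$ is stable.*

*Proof.* We have
$$\mathcal L(f)=\sum_jc_j\mathcal L(\ell_j^+)+A\int(f_S-f)+o(1),$$
so $\mathcal L(f)\ge0$. If $\mathcal L(f)=0$, then $f_S\to f$ in $L^1$ and $\sum c_j\mathcal L(\ell_j^+)\to0$. Now $\mathcal L(\ell^+)$ has a positive lower bound when $|\nabla\ell|=1$ and $\{\ell=0\}$ meets a given compact subset of the interior. Hence the Hessian of $f_S$ tends to zero in the interior, and $f$ is affine. ∎

### 3.2. Rationality of a single crease

In coordinates $(p,q)$, let $\triangle$ be the triangle with vertices $(0,0)$, $(a,0)$, $(0,b)$, and put
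$$\Lambda_{a,b}(f)=\int_0^af(p,0)\,dp+\int_0^bf(0,q)\,dq-2\int_\triangle f .$$
With $\gamma=(1-a)(1-b)$ and $r=a+b-2-\gamma$, direct integration gives
$$\Lambda_{a,b}(1)=1-\gamma,\qquad \Lambda_{a,b}(p+q)=\frac{r^2-(\gamma+2)^2}6+1-\gamma,\qquad \Lambda_{a,b}(p-q)=\frac{(a-b)(r+4-\gamma)}6. \tag{3.3}$$

The next lemma is a local form of Donaldson's rationality argument.

**Lemma 3.2.** *Let $W$ be a rational polygon, possibly unbounded. Assume that $A$ is rational and that $\sigma$ is a positive rational multiple of lattice length on each edge. Let $\ell$ change sign on $W$, with $W\cap\{\ell\ge0\}$ compact. Suppose that $\mathcal L(\ell^+)=0$, and that $\mathcal L(\tilde\ell^+)\ge0$ for all $\tilde\ell$ near $\ell$. Then a positive multiple of $\ell$ is a limit of rational affine functions $\tilde\ell$ with $\mathcal L(\tilde\ell^+)=0$.*

*Proof.* The first variation gives
$$\mathcal L(f\,\mathbf 1_{\ell>0})=0\quad\text{for all affine }f. \tag{3.4}$$
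We distinguish cases according to the endpoints of the chord $\{\ell=0\}$. If both are vertices, the chord is rational.

Suppose exactly one endpoint is a vertex. Let $f$ be a rational equation of the edge containing the other. As that endpoint moves along its edge, the left side of (3.4) is a nonconstant rational affine function of its position. So the endpoint is rational.

Suppose the endpoints are interior to parallel edges. Normalize the derivative of $\tilde\ell$ along these edges to be a fixed rational number. Then $\mathcal L(\tilde\ell^+)$ is a quadratic polynomial in $\tilde\ell$ with rational coefficients. Its critical set is a rational affine subspace, on which it is constant.

Finally, suppose the endpoints are interior to nonparallel edges. Choose rational equations $p,q\ge0$ of these edges, scaled so that $\sigma$ is $c\,dp$ and $c\,dq$ on the edges, and $A$ times the area form is $2c\,dp\,dq$. Let $(a,0)$ and $(0,b)$ be the endpoints. The functional in (3.4) differs from $\pm c\Lambda_{a,b}$ by a rational functional that is locally independent of $(a,b)$. So the three numbers in (3.3) are rational.

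Let $\tilde\ell=\pm(1-p/\tilde a-q/\tilde b)$. Up to an affine function of $(1/\tilde a,1/\tilde b)$, we have
$$\mathcal L(\tilde\ell^+)=c\big(\tilde a/2+\tilde b/2-\tilde a\tilde b/3\big).$$
The second derivatives in $1/\tilde a$ and in $1/\tilde b$ are nonnegative at the minimum, so $a,b\le\frac32$. Hence $r+4-\gamma=3(a+b)-2ab>0$.

Now apply any field automorphism of $\mathbb C$. By (3.3), it fixes $\gamma$ and sends $r$ to $\pm r$. It also fixes
$$36\,\Lambda_{a,b}(p-q)^2=\big((r+\gamma)^2-4\gamma\big)(r+4-\gamma)^2,$$
whose odd part in $r$ is $8r^3$. So it fixes $r$. It therefore fixes $a+b$ and, by (3.3), also $a-b$. Thus $a,b\in\mathbb Q$. ∎

## 4. From K-polystability to uniform stability

In this section we prove Theorem A. By [BDL20], we need only show that K-polystability implies existence. So assume that $(X,L)$ is K-polystable, and that $A\le0$ or $g\ge1$.

The Futaki invariant vanishes. By Lemma 2.2, $\mathcal M$ is therefore unchanged when an affine function of $x$ is added to the concave data.

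If the connected centralizer of $T$ were larger than $T$, it would contain a two-dimensional commutative linear group with an open orbit. Then $X$ would be rational with $-K_X$ effective, so $g=0$ and $A>0$. Hence Theorem 1.2 applies. By Proposition 2.1, it suffices to find $\delta>0$ such that
$$\mathcal M(\chi)\ge\delta\,\mathrm J_T(\chi) \tag{4.1}$$
for all invariant filtrations $\chi$.

By Lemma 2.2, (F1) and (F2), we know that

$(*)$ $\mathcal M(G)\ge0$ for admissible $G$, with strict inequality if $G$ is nonconstant but constant on some open set.

Below, $\delta$ denotes various positive constants independent of $\chi$.

### 4.1. Nonpositive scalar curvature

Assume $A\le0$. For a function $\phi$ on $I$, set
$$\mathcal L_0(\phi)=d(x_-)\phi(x_-)+d(x_+)\phi(x_+)+\int(\kappa-Ad)\phi.$$
Then (2.1) reads
$$\mathcal M(\chi)=\mathcal L_0(-\tau)-A\int(d\cdot\tau-e)+\sum_\pm(d\cdot\tau-e)(x_\pm)+\sum_y\int\frac{\tau-\beta_y}{m_y}.$$
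Since $\inf_y\beta_y\le G\le\tau$, we have $0\le d\cdot\tau-e\le d\cdot\sum_y(\tau-\beta_y)$. Hence
$$\mathcal M(\chi)\ge\mathcal L_0(-\tau)+\delta\int(d\cdot\tau-e). \tag{4.2}$$

The function $F(c)=\mathcal L_0((x-c)^+)=\mathcal L_0((c-x)^+)$ is piecewise cubic, with rational coefficients and breakpoints. By $(*)$, it is positive at rational interior points of $I$. An irrational zero would be an irrational double root of a nonzero rational polynomial of degree at most three, which is impossible. So $F>0$ in the interior of $I$.

Let $x_0$ be the midpoint of $I$. We claim that
$$F(c)\ge\delta\int(x-c)^+d(x)\,dx\qquad\text{for }c\ge x_0.$$
Only the limit $c\to x_+$ needs attention. If $d(x_+)>0$, then $F$ vanishes to first order there. If $d(x_+)=0$, the integral vanishes to order three and $F$ to order at most three. This proves the claim, and the symmetric statement holds for $c\le x_0$.

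Add an affine function so that $\tau\le\tau(x_0)=0$. Then $-\tau$ is a positive superposition of the functions $(x-c)^+$ with $c\ge x_0$ and $(c-x)^+$ with $c\le x_0$. Thus $\mathcal L_0(-\tau)\ge-\delta\int d\cdot\tau$. By (4.2),
$$\mathcal M(\chi)\ge-\delta\int e\ge\delta V\,\mathrm J_T(\chi),$$
which proves (4.1).

### 4.2. Positive genus

Assume $A>0$ and $g\ge1$. Let $\mathcal L_y$ be the functional of §3 on $P_y$, where $\sigma$ is $dx/m_y$ on the lower boundary and $ds$ on the vertical edges. Let $Z_y$ be the segment joining the two upper corners of $Q_y$, and $Q'_y$ the part of $P_y$ below $Z_y$.

Call an affine function $\ell$ a *cap* if $\ell\le0$ on $Z_y$ and $\ell>0$ somewhere on $Q_y'$. A cap is strictly decreasing in $s$.

**Lemma 4.1.** *There is $\delta>0$ such that $\mathcal L_y(\ell^+)\ge\delta\int\ell^+$ for all $y$ and all caps $\ell$.*

*Proof.* Only finitely many distinct polygons occur, so we may fix $y$. Normalize $|\nabla\ell|=1$. If $\max\ell$ is small, the bound follows from (3.1). The other caps form a compact family. It thus suffices to show that $\mathcal L_y(\ell^+)=\mathcal M(-\ell^+)$ is positive for every cap.

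If $\ell<0$ on $Z_y$ and $\ell$ is rational, then $-\ell^+$ is admissible, and $(*)$ gives positivity. By Lemma 3.2, positivity extends to all real caps with $\ell<0$ on $Z_y$.

Suppose now that $\ell$ vanishes at an endpoint of $Z_y$, say the left one. For small $\epsilon>0$, put
$$G=-\max\{\ell^+,\tfrac12(x_-+\epsilon-x)^+\}.$$
This is a uniform limit of admissible functions, so $\mathcal M(G)\ge0$. Passing from $-\ell^+$ to $G$ has the following effects on (2.1).

- The term $A\int e$ decreases.
- The function $\beta_y$ is unchanged, because $d(x_-)>0$.
- The term $-e(x_-)$ increases by $\epsilon^2/8$.
- The integral $\int\tau$ decreases by $\epsilon^2/4$, and $\tau$ occurs with coefficient $1/m_y-\kappa\ge2g-1\ge1$.

Hence $\mathcal M(-\ell^+)\ge\mathcal M(G)+\epsilon^2/8>0$. ∎

*End of the proof of Theorem A.* Add an affine function so that $\tau(x_\pm)=0$. Then $\tau\ge0$. Set $f_y=(-G_y)^+$. For each $x$,
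$$\int(-G)^+ds=\sum_y\int f_y\,ds.$$
We also have $\kappa\le0$ and $\tau-\beta_y\ge(-\beta_y)^+$. Thus (2.1) gives
$$\mathcal M(\chi)\ge A\int_\Delta G^++\sum_y\mathcal L_y(f_y). \tag{4.3}$$

The function $f_y$ is convex, nonnegative and nonincreasing in $s$, and it vanishes at both ends of $Z_y$. It therefore vanishes on and above $Z_y$.

Apply (3.2) to $f_y$ on $Q'_y$, with no point of $S$ in the interior of $Z_y$, and choose signs so that $\ell_j\le0$ on $Z_y$. The affine term then vanishes on $Z_y$ and is nonnegative on $Q_y'$. So $(f_y)_S$ is a positive combination of functions $\ell^+$, with $\ell$ a cap. Since $(f_y)_S\ge f_y$, with uniform convergence on the boundary, Lemma 4.1 yields $\mathcal L_y(f_y)\ge\delta\int f_y$. By (4.3),
$$\mathcal M(\chi)\ge\delta\int_\Delta|G|.$$

Finally, let $\bar G$ be the mean of $G$. Shrink $\Delta$ by the factor $\frac12$ toward a maximum point of $G$. By concavity, the mean of $G$ on the smaller polygon is at least $\frac12(\max G+\bar G)$. Hence $\max G-\bar G\le10V^{-1}\int|G|$, and (4.1) follows. ∎

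## 5. A polygon with two irrational chords

In this section we construct the combinatorial data for Theorem B. We take $C=\mathbb P^1$, with $\psi_y=0$ for $y\notin\{0,\infty,1,-1\}$, and
$$\psi_1=-(x_L-x)^+,\qquad\psi_{-1}=-(x-x_R)^+,\qquad x_-<x_L<x_R<x_+ .$$
We use four partitions $\Pi\in\{\pm\}^2$ of $\mathbb P^1$. The point $0$ lies in $C_-$, the points $1$ and $-1$ are placed according to $\Pi$, and all other points lie in $C_+$. The corresponding polygons $\Delta^\Pi$ carry the boundary measure $\sigma$ equal to $dx/m_\infty$ above, $dx/m_0$ below, and $ds$ on the vertical edges.

For $W\subset\Delta^\Pi$, write
$$\mathcal L_W(f)=\int_{W\cap\partial\Delta^\Pi}f\,d\sigma-A\int_Wf\,dx\,ds.$$

**Proposition 5.1.** *There are rational data $I,x_L,x_R,\psi_0,\psi_\infty$ with the following properties, where $A$ is defined by (1.1).*

1. *The polygon $\{-\psi_0\le s\le\psi_\infty\}$ is Delzant. The functions $\psi_0,\psi_\infty$ have positive slope near $x_-$ and negative slope near $x_+$. We have $0<d(x_-)<d(x_+)$ and $A>0$.*
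2. *There are two disjoint chords $\Gamma_1,\Gamma_3$, common to all $\Delta^\Pi$ and lying on nonvertical irrational lines. They cut $\Delta^\Pi$ into pieces $W_1,W_2,W_3$, each with at least $15$ rational vertices. For $i=1,3$, the piece $W_i$ is the part above the line of $\Gamma_i$.*
3. *$\mathcal L_{W_2}$ vanishes on all affine functions, while $\mathcal L_{W_1}$ and $\mathcal L_{W_3}$ vanish on $1$ and $x$.*
4. *For each $\Pi$, one can replace $1/m_\infty$ and $1/m_0$ by densities $\rho_+^\Pi,\rho^\Pi_-\in(0,1]$ so that all three pieces become stable. For some probability distribution on the four partitions, of full support, the expectations of $\rho_+^\Pi$ and $\rho_-^\Pi$ are $1/m_\infty$ and $1/m_0$. Further, $\rho^\Pi_\pm\le\frac34$ on some interval $J\subset(x_L,x_R)$.*

The construction depends on a small number $\varepsilon$ with $1/\varepsilon\in\mathbb N$, and on an integer $N$ that is large and divisible in terms of $\varepsilon$. We use the coordinates $(x,z)$, where $z=s/N$. We define $\mathcal L_W$ using the value $A=2/N$, so that the area term is $2\int f\,dx\,dz$. Once (3) is established, this value agrees with (1.1).

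### 5.1. The two chords

Denote conjugation in $\mathbb Q(\sqrt2)$ by a prime. For $u\in\mathbb Q(\sqrt2)$, set
$$\gamma=\frac{u+u'}{2-1/u-1/u'}\in\mathbb Q,\qquad a=1+u,\qquad b=1+\gamma/u .$$
Then $\gamma=(1-a)(1-b)$, and $r=u+\gamma/u-\gamma$ satisfies $r'=-r$. By (3.3), the numbers $\Lambda_{a,b}(1)$ and $\Lambda_{a,b}(p+q)$ are rational.

The pairs $(u,u')$ are dense in $\mathbb R^2$. Near each of the points $(-1,2\pm\sqrt3)$, the map $(u,u')\mapsto(a,b)$ is a diffeomorphism onto a neighborhood of $(0,0)$. Indeed, $\gamma=1$ and $\partial\gamma/\partial u'\ne0$ at these points. There we also have
$$(a',b')=(3\pm\sqrt3,\,3\mp\sqrt3),\qquad\Lambda_{a',b'}(p-q)=\pm2\sqrt3.$$

Using the two signs respectively, choose $(a_1,b_1)$ and $(a_3,b_3)$ with
$$\varepsilon<b_1<a_1<\varepsilon+\varepsilon^2,\qquad2\varepsilon<b_3<a_3<2\varepsilon+\varepsilon^2.$$
Both $a_i$ are irrational, since $a_i'\ne a_i$. Write $\Lambda_i=\Lambda_{a_i,b_i}$ and $\vartheta_i=\Lambda_i(p-q)$, and set
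$$n_1=1,\qquad n_3=-\frac{\vartheta_3-\vartheta_3'}{\vartheta_1-\vartheta_1'}.$$
Then $n_3$ is rational, $n_3\to1$ as $\varepsilon\to0$, and
$$\vartheta_1/n_1+\vartheta_3/n_3\in\mathbb Q. \tag{5.1}$$

Put $O_1=(-\varepsilon,0)$ and $O_3=(2\varepsilon,0)$. Use the coordinates $p,q=n_1(x+\varepsilon)\pm z$ at $O_1$, and $p,q=n_3(2\varepsilon-x)\pm z$ at $O_3$. Let $\Gamma_i$ join $(a_i,0)$ to $(0,b_i)$ in these coordinates. Since $a_i>b_i$, this chord is not vertical, and $O_i$ lies above its line.

The points $O_1,O_3$ and the endpoints of the two chords span a convex hexagon $H$. As $\varepsilon\to0$, the hexagon $\varepsilon^{-1}H$ tends to the one with vertices
$$(-1,0),\quad(-\tfrac12,\pm\tfrac12),\quad(1,\pm1),\quad(2,0).$$
The limiting chords cut this into a triangle $W_1^0$, a trapezoid $W_2^0$ and a triangle $W_3^0$.

On a triangle, put mass $\frac23\,\mathrm{area}$ at each vertex. On the trapezoid, average the measures obtained in this way from its two triangulations. This gives positive measures $\sigma_i^0=\sum_j\mu_j^0\delta_j$ on the vertices of $W_i^0$, such that
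$$\int f\,d\sigma_i^0-2\int_{W_i^0}f\quad\begin{cases}=0&\text{if $f$ is affine,}\\>0&\text{if $f=\ell^+$ and $\ell$ changes sign on $W_i^0$.}\end{cases} \tag{5.2}$$

### 5.2. A Delzant approximation

We now approximate $H$ by a Delzant polygon whose boundary measure is concentrated near the vertices of $H$. Put $\bar m=\varepsilon^{-2}$. Attach to each corner of each of the three pieces of $H$ a parameter $\mu_j$ close to $\mu_j^0$. Fix a rational number $c_0$ with $0<c_0<\frac14\min\mu_j^0$.

Let $E$ be a side of $H$, with projection $[x',x'']$ to the $x$-axis. It belongs to exactly one piece. Let $\mu',\mu''$ be the parameters of its endpoints in that piece, divided by two in the case of $O_1$ and $O_3$. We call $[x'+\mu'\varepsilon^2,\,x''-\mu''\varepsilon^2]$ the *light interval* of $E$.

Let $\theta_E$ be the sum of the following convex functions of $x$.

- A function that vanishes to the left of the light interval, has slopes $\frac1{\bar m},\frac1{\bar m-1},\dots,\frac12$ on equal subintervals of it, and has slope $1$ to the right of it.
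- Four *clusters* $\Phi(x-x_0)$, where $\Phi(x)=\sum_{j=1}^4\max\{|x|,\xi_j\}$. The centers $x_0$ are rational, with two in $(x',x'+c_0\varepsilon^2)$ and two in $(x''-c_0\varepsilon^2,x'')$. The radii $0<\xi_1<\dots<\xi_4$ are rational and common to all clusters. They are so small that the intervals $[x_0-2\xi_4,x_0+2\xi_4]$ are disjoint and stay in these zones.

If $E$ contains $O_i$, subtract an affine function so that $\theta_E$ vanishes near and beyond the endpoint of $E$ on $\Gamma_i$. In all cases, consecutive slopes of $\theta_E$ are Farey neighbors, and the slopes outside the light interval are integers.

Assume $Nn_3\in\mathbb Z$. For the two upper sides through $O_1$ and $O_3$, let $\ell_E(x)$ be the affine function whose graph contains $E$. For the middle upper side, raise that function by $N^{-1/2}$, and approximate it within $O(1/N)$ by a rational affine function $\ell_E$ with slope in $N^{-1}\mathbb Z$. Set
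$$\psi_\infty=\min_E\,(N\ell_E-\theta_E),$$
the minimum being over the three upper sides.

The minimum switches at two points. Both lie on the boundary of the middle piece, at distance of order $N^{-1/2}$ from the chords, and between integer slopes. Split each of these two kinks into kinks of size one, placed symmetrically with spacing $N^{-3}$. This leaves $\psi_\infty$ unchanged elsewhere. Define $\psi_0$ in the same way from the lower sides, after reflecting $z$.

Put $x_L=-\varepsilon+c_0\varepsilon^2$ and $x_R=2\varepsilon-c_0\varepsilon^2$. Define $x_-$ near $-\varepsilon$ and $x_+$ near $2\varepsilon$ by $d(x_-)=1/N$ and $d(x_+)=2/N$.

Consecutive slopes of $\psi_0$ and $\psi_\infty$ are Farey neighbors, and the extreme slopes are integers. So the normal fan of $\{-\psi_0\le s\le\psi_\infty\}$ is smooth. The $\Gamma_i$ are chords of each $\Delta^\Pi$. Their endpoints are interior to edges supported on the lines $p=0$ and $q=0$, where $\sigma=dx$.

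The middle piece $W_2$ does not depend on $\Pi$. Each outer piece has two versions $W_i^\pm$. Put
$$\mathcal L_2=\mathcal L_{W_2},\qquad\mathcal L_i=\tfrac12\big(\mathcal L_{W_i^+}+\mathcal L_{W_i^-}\big)\quad(i=1,3).$$

A light interval carries $\sigma$-mass $O(\varepsilon\log\bar m/\bar m)=o(\varepsilon^2)$. The vertical edges carry mass $O(1/N)$. Elsewhere, $\sigma=dx$. Dilate by $\varepsilon^{-1}$ and divide $\sigma$ by $\varepsilon^2$. As $\varepsilon\to0$, with $N$ large enough, each piece then converges to $(W_i^0,\sum\mu_j\delta_j)$, uniformly in the parameters.

Vary three parameters in each piece, keeping the fourth one of the trapezoid equal to $\mu_j^0$. The rescaled restriction of $\mathcal L_i$ to affine functions is a continuous map from these parameters to $\mathbb R^3$. By (5.2), it converges uniformly to an invertible affine map that vanishes at $\mu^0$. By Brouwer's theorem, we can therefore choose real parameters, tending to $\mu^0$, such that each $\mathcal L_i$ vanishes on affine functions.

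The shear $z\mapsto z+(x_L-x)^+/N$ takes $W_1^+$ to $W_1^-$, and preserves both measures. So $\mathcal L_{W_1^+}$ and $\mathcal L_{W_1^-}$ agree on functions of $x$, and
$$\mathcal L_{W_1^-}(z)-\mathcal L_{W_1^+}(z)=N^{-1}\mathcal L_1\big((x_L-x)^+\big)>0.$$
The inequality holds because, for $x\le x_L$, the boundary has total density $2$, while the slices have height $O(\varepsilon)$. The same argument applies to $W_3$. Thus
$$\mathcal L_{W_i^+}(z)<0<\mathcal L_{W_i^-}(z)\quad(i=1,3),\qquad\text{and these numbers are }O(1/N). \tag{5.3}$$

### 5.3. Making the polygon rational

Fix $\varepsilon$ and $N$, and move the endpoints of the light intervals to nearby rational numbers. All the polygons $\Delta^\Pi$ are now rational.

Compare $\Gamma_i$ with a rational chord joining the same two edges. On rational affine functions, we find modulo $\mathbb Q$ that
$$\mathcal L_1\equiv\frac{\Lambda_1}{2n_1},\qquad\mathcal L_3\equiv\frac{\Lambda_3}{2n_3},\qquad\mathcal L_2\equiv-\frac{\Lambda_1}{2n_1}-\frac{\Lambda_3}{2n_3}.$$
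In both coordinate systems, $x$ is a rational affine function of $p+q$, and $z=(p-q)/2$. By §5.1, and in particular (5.1), the seven numbers
$$\mathcal L_i(1),\quad\mathcal L_i(x)\quad(i=1,2,3),\qquad\mathcal L_2(z) \tag{5.4}$$
are rational. They are also as small as we wish. We remove them using the clusters.

Pair an upper and a lower cluster of the same piece, with centers $x_0$ and $\tilde x_0$. Near them, the boundary is given by
$$z=l(x)-\Phi(x-x_0)/N,\qquad z=\tilde l(x)+\Phi(x-\tilde x_0)/N,$$
with $l,\tilde l$ rational and affine. Change the radii of both clusters in the same way, so that $\sum\xi_j^2$ increases by $\eta$. Then $\Phi$ changes by a compactly supported even function of integral $\eta$. For affine $f$, the number $\mathcal L_W(f)$ changes by exactly
$$\frac{2\eta}N\Big(f\big(x_0,l(x_0)\big)+f\big(\tilde x_0,\tilde l(\tilde x_0)\big)\Big). \tag{5.5}$$
This is immediate for $f=1$ and $f=x$. For $f=z$, the two boundary terms cancel, as do the two area terms involving $\Phi^2$.

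In an outer piece, use one pair near each end. In the middle piece, use three disjoint pairs: upper left with lower left, upper right with lower right, and upper left with lower right. Their midpoints are close to $\varepsilon(-\frac12,0)$, $\varepsilon(1,0)$ and $\varepsilon(\frac14,-\frac14)$, so they are not collinear.

By (5.5), the vanishing of (5.4) is an invertible rational linear system in seven unknowns $\eta$. Its solution is rational and small. By Lagrange's four-square theorem and stereographic projection, rational points are dense on every sphere $\sum_{j=1}^4\xi_j^2=R$ with $R\in\mathbb Q_{>0}$. So the solution is realized by rational radii close to the original ones.

All changes made here are arbitrarily small. They therefore preserve (5.3), as well as the convergence of the rescaled pieces to $(W_i^0,\sigma_i^0)$. The clusters provide more than $15$ rational vertices in each piece. This proves (1)–(3) of Proposition 5.1.

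### 5.4. Stability of the pieces

Let $J=J_1$ and $J_3$ be the middle thirds of $[-\varepsilon,-\varepsilon/2]$ and $[\varepsilon,2\varepsilon]$. Over $J_i$, replace the upper and lower densities on $W_i^\pm$ by $1/m_\infty+\zeta_i^\pm$ and $1/m_0-\zeta_i^\pm$. This does not affect functions of $x$. Choose the constants $\zeta_i^\pm$ so that the modified functional also vanishes on $z$.

By (5.3), $\zeta_i^+$ and $\zeta_i^-$ have opposite signs, and $|\zeta^\pm_i|<1/(2\bar m)$ for $N$ large. Give the two signs positive probabilities for which $\zeta_i^\pm$ has mean zero, independently for $i=1,3$. The resulting densities $\rho^\Pi_\pm$ have the required expectations. They lie in $[1/(2\bar m),1]$, and are at most $\frac34$ on $J$.

It remains to prove stability. Let $W$ be a piece, with modified measure $\sigma$ and functional $\mathcal L$. By Lemma 3.1, we need only show that $\mathcal L(\ell^+)>0$ when $|\nabla\ell|=1$ and $\ell$ changes sign on $W$. The constants $c,C$ below do not depend on $\varepsilon$ or $N$.

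By the *corners* of $W$ we mean the endpoints of its chords, together with an endpoint of its vertical edge if it has one. Let $\eta=\max_W\ell$, and let $\eta_0$ be the maximum of $\ell^+$ over the corners. From each corner issues a boundary arc of length $c\varepsilon^2$ on which $\sigma$ is at least $c$ times arc length. Hence
$$\int\ell^+d\sigma\ge c\,\eta_0\min\{\eta_0,\varepsilon^2\}. \tag{5.6}$$
Fix a small constant $c_1>0$.

*Case 1: $\eta\le c_1\varepsilon^2$.* Split the boundary integral in (3.1) into the chords and the rest. Using (5.6), we get
$$2\int_W\ell^+\le C\varepsilon\eta_0^2+C\bar m\,\eta\int\ell^+d\sigma\le C(\varepsilon+c_1)\int\ell^+d\sigma.$$

*Case 2: $c_1\varepsilon^2\le\eta\le c_1\varepsilon$.* For $N$ large, $W$ lies within $c_1\varepsilon^2/2$ of the convex hull of its corners, so $\eta_0\ge\eta/2$. By (3.1) and (5.6),
$$2\int_W\ell^+\le C\varepsilon\eta^2\le C(\varepsilon+c_1)\int\ell^+d\sigma.$$

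In both cases $\mathcal L(\ell^+)>0$ when $c_1$ and $\varepsilon$ are small. Since $\mathcal L(\ell^+)=\mathcal L((-\ell)^+)$, only one case remains.

*Case 3: both $\max\ell$ and $\max(-\ell)$ are at least $c_1\varepsilon$.* After rescaling, these functions lie in a compact family, and their limits change sign on $W_i^0$. Positivity for small $\varepsilon$ follows from (5.2) and the convergence to $(W_i^0,\sigma_i^0)$.

This completes the proof of Proposition 5.1. ∎

## 6. The counterexample

We now prove Theorem B, using the data of Proposition 5.1.

### 6.1. The surface

Let $Y$ be the polarized toric surface with polygon $\{-\psi_0\le s\le\psi_\infty\}$ and torus coordinates $(t,w)$. The torus $T$ scales $t$. It fixes pointwise the curves $E_\pm$ corresponding to the vertical edges.

Let $X$ be the blow-up of $Y$ at the point $w=1$ of $E_-$ and the point $w=-1$ of $E_+$. Let $L$ be the pullback of the polarization, minus $x_L-x_-$ and $x_+-x_R$ times the respective exceptional curves.

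Then $L$ has degree $d(x_\pm)>0$ on the strict transforms of $E_\pm$. It has degrees $x_+-x_L$ and $x_R-x_-$ on the strict transforms of $\{w=1\}$ and $\{w=-1\}$, and it is clearly positive on the other $T$-invariant curves. The finitely many classes of invariant curves generate the cone of curves, so $L$ is ample. The multiplicity conditions at the two points show that its section ring is the one given in §1.3 by $\psi_0,\psi_\infty,\psi_1,\psi_{-1}$.

The strict transform of the toric boundary is anticanonical, so $K_X\cdot L<0$. By Proposition 5.1(1), any three consecutive edge normals lie in an open half-plane. Hence every boundary curve of $Y$ has negative self-intersection, and $\operatorname{Aut}^0(Y)$ is the two-dimensional torus. The group $\operatorname{Aut}^0(X)$ is the connected stabilizer of the two points, which is $T$. This proves Theorem B(1).

### 6.2. Semistability

Let $\chi$ be an invariant filtration, with concave functions $G^\Pi$ on $\Delta^\Pi$. Put $\omega=\sum_{y\ne0,\infty}(\tau-\beta_y)\ge0$. Since $\kappa=1/m_0+1/m_\infty$, we have
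$$\mathcal M(\chi)=A\int e-e(x_-)-e(x_+)-\int\Big(\frac{\beta_0}{m_0}+\frac{\beta_\infty}{m_\infty}-\omega\Big).$$
On the upper boundary,
$$G^\Pi=\inf_{C_+}\beta_y\ge\beta_\infty-\sum_{y\in C_+\setminus\{\infty\}}(\tau-\beta_y),$$
and similarly on the lower boundary. Multiply these inequalities by $\rho^\Pi_\pm$ and take expectations. Writing $\mathcal L^\Pi_{W_i}$ for the functionals with the modified densities, Proposition 5.1(4) gives
$$\mathcal M(\chi)\ \ge\ \mathbb E\sum_{i=1}^3\mathcal L^\Pi_{W_i}(-G^\Pi)+\frac14\int_J\omega\ \ge\ 0. \tag{6.1}$$

Now let $\chi$ come from an arbitrary test configuration. Define $\chi^-(t^ih)$ as the maximum of $\chi$ on the sections whose term of lowest weight is $t^ih$. Define $\chi^+$ in the same way, using the term of highest weight. These are invariant filtrations with the same jumping values as $\chi$. Proposition 2.1 and (6.1) give $\mathrm{DF}(\chi)\ge0$. By (F1), we also have $\mathrm M^{\rm NA}\ge0$ on all test configurations.

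### 6.3. The equality case

Let $\chi$ be a normal test configuration with $\mathrm{DF}(\chi)=0$. Then $\mathrm M^{\rm NA}(\chi)=\mathrm{DF}(\chi)$, so $\chi(f^j)=j\chi(f)$ by (F1).

Consider the concave data of either $\chi^-$ or $\chi^+$. By (6.1), each $G^\Pi$ is affine on each piece, and $\omega=0$ almost everywhere on $J$.

**Lemma 6.1.** *Each $G^\Pi$ is a rational affine function of $x$ alone.*

*Proof.* We first show that $G=G^\Pi$ has rational coefficients on each piece $W_i$. If $G$ is constant on $W_i$, its value is an atom of $\mathrm{DH}(\chi)$, and is rational by Lemma 1.1.

Otherwise, the image of Lebesgue measure on $W_i$ has a density that is concave on its support. This density has a strict kink at every interior value taken at a vertex. Away from the six numbers $\min_{W_j}G$ and $\max_{W_j}G$, the densities of the other pieces are locally concave, so they cannot cancel such a kink. By Lemma 1.1, the value of $G$ at a vertex of $W_i$ is thus rational, unless it is one of these six numbers.

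Each value is taken at no more than two vertices of $W_i$. So $G$ takes rational values at three or more rational vertices of $W_i$, and $G|_{W_i}$ is rational.

Two rational affine functions that agree on an irrational line are equal. Hence $G^\Pi$ is affine on all of $\Delta^\Pi$.

Over almost every point of $J$, we have $\psi_y^\lambda=0$ for $y\neq0,\infty$, so the four functions $G^\Pi$ agree there. They are therefore restrictions of a single affine function. Its integral over $\Delta^\Pi$ is $\int e$, which does not depend on $\Pi$. The integrals of $1$ and $x$ do not depend on $\Pi$ either, but that of $s$ does. So the coefficient of $s$ is zero. ∎

Write $\alpha^\pm x+c^\pm$ for the function attached to $\chi^\pm$. Both functions send $V^{-1}d(x)\,dx$ to $\mathrm{DH}(\chi)$. If $\alpha^-<0<\alpha^+$, then $d$ is symmetric about the midpoint of $I$, contradicting $d(x_-)<d(x_+)$. So $\alpha^-\ge0$ or $\alpha^+\le0$. The two cases are symmetric, and we assume the first.

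Let $\chi'$ be the invariant filtration equal to $\alpha^-i+c^-k$ on the weight $i$ part of $R_k$. It is of finite type, and $\chi'(f^j)=j\chi'(f)$. If $f\in R_k$ has lowest term $t^ih$, then
$$\chi(f)\le\chi^-(t^ih)\le\alpha^-i+c^-k=\chi'(f).$$
Since $\mathrm{DH}(\chi)=\mathrm{DH}(\chi')$, (F3) yields $\chi=\chi'$. As $\chi$ is $\mathbb Z$-valued and consecutive weights occur, $\alpha^-$ is an integer. So $\chi$ is a product test configuration, which proves Theorem B(2).

### 6.4. Absence of extremal metrics

Let $z=\lambda_i(x)$ be the line of $\Gamma_i$. On $Q_0=\Delta^{++}$, consider
$$G=\min\{z,\lambda_1(x),\lambda_3(x)\}.$$
By Proposition 5.1(2), this function equals $\lambda_1$, $z$ and $\lambda_3$ on $W_1$, $W_2$ and $W_3$ respectively. By Proposition 5.1(3),
$$\mathcal M(G)=-\mathcal L_{W_1}(\lambda_1)-\mathcal L_{W_2}(z)-\mathcal L_{W_3}(\lambda_3)=0.$$

Replacing the $\lambda_i$ by rational approximations gives admissible functions $G_j$ converging uniformly to $G$. Thus $\mathcal M(G_j)\to0$. On the other hand, $G$ is not affine. The difference between the maximum and the mean of $G_j+cx$ therefore has a positive lower bound, independent of $c\in\mathbb R$ and of large $j$.

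By Lemma 2.2, we obtain $T$-equivariant test configurations with $\mathrm{DF}/\mathrm J_T\to0$. The Futaki invariant vanishes by §6.2, and $\operatorname{Aut}^0(X)=T$. Theorem 1.2 now shows that $c_1(L)$ contains no extremal metric. Replacing $L$ by an integral multiple completes the proof of Theorem B. ∎
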